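\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prob}[Thm]{Problem}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\calA{\mathcal{A}}
\def\calL{\mathcal{L}}
\def\calM{\mathcal{M}}
\def\Mfr{\mathcal{M}^{\mathrm{fr}}}
\def\Diff{\mathrm{Diff}}
\def\Cont{\mathrm{Cont}}
\def\Symp{\mathrm{Symp}}
\def\Aut{\mathrm{Aut}\,}
\def\Lk{\mathrm{Lk}}
\def\st{\mathrm{st}}
\def\tV{\widetilde{V}}
\def\teta{\tilde{\eta}}
\def\VI{\mathcal{V}_{\mathrm{I}}}
\def\VII{\mathcal{V}_{\mathrm{II}}}
\def\BII{B_{\mathrm{II}}}

\begin{document}
\title[Kontsevich's classes for contact sphere bundles]{On Kontsevich's characteristic classes for contact sphere bundles}
\author{Claude}
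\date{Autonomous unpublished manuscript}

\begin{abstract}
The contactomorphism group of the standard 3-sphere is homotopy equivalent to $U(2)$. We prove that the analogous statement fails in every higher dimension: for $d=2n-1\geq 5$, the contactomorphism group of the standard sphere $S^d$ has infinite dimensional rational homotopy. In degree $k(d-3)-1$ its rank modulo $U(n)$ is at least the dimension of the space of trivalent graphs with $2k$ vertices modulo the AS and IHX relations. In particular, the contactomorphism group of $S^5$ has non-unitary rational homotopy in every odd degree. The elements are constructed by subcritical Weinstein surgery in families and are detected by Kontsevich's characteristic classes.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Kontsevich \cite{Kon} used configuration space integrals to attach characteristic classes to framed bundles of homology spheres. Watanabe \cite{W06} evaluated the classes of trivalent graphs on bundles built by parametrized clasper surgery, and deduced that the diffeomorphism group of the 7-disk has rational homotopy in infinitely many degrees. He later extended this to all odd dimensions at least 5 \cite{W09}. In even dimensions the same method disproves the 4-dimensional Smale conjecture \cite{W18,W21}.

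In this paper we show that such bundles can be built inside contact geometry. Let $\Cont(S^d,\xi_\st)$ be the group of coorientation preserving contactomorphisms of the standard sphere of dimension $d=2n-1$. It contains $U(n)$, and the contact analogue of the Smale conjecture asks whether the inclusion is a homotopy equivalence. For $d=3$ it is, by a theorem of Eliashberg \cite{El,EM2}. In higher dimensions Casals and Sp\'a\v{c}il \cite{CS} showed that the inclusion is injective on homotopy groups. The closest earlier work that we know of is that of Eliashberg and Kragh \cite{EK}, who use the stable $h$-cobordism space to find further homotopy in contactomorphism groups. We know their work only in outline; as we understand it, it concerns degrees that are small compared with the dimension. We are not aware of an earlier answer for $S^5$, nor of a dimension in which the rational homotopy of $\Cont(S^d,\xi_\st)$ was known to be infinite dimensional.

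Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:sphere}) gives, for every odd $d\geq 5$ and every $k\geq 1$,
\[ \dim\ \frac{\pi_{k(d-3)-1}\Cont(S^d,\xi_\st)\otimes\Q}{\pi_{k(d-3)-1}U(n)\otimes\Q}\ \geq\ \dim\calA_{2k}\ \geq\ 1, \]
where $\calA_{2k}$ is the space of connected trivalent graphs with $2k$ vertices modulo AS and IHX. So the contact Smale conjecture holds in dimension 3 and fails in all higher dimensions. The new elements are supported in a Darboux ball. They remain independent as families of diffeomorphisms, and by the Alexander trick they are trivial as families of homeomorphisms. For $d=7$ this lifts the estimate of \cite{W06} from the diffeomorphism group to the contactomorphism group. It also follows that the group of Liouville automorphisms of $\R^{2n}$ is not equivalent to $U(n)$ for $n\geq3$ (Corollary~\ref{cor:liouville}).

The leaves of the claspers in \cite{W06,W09} have the middle dimension. In a contact manifold this is the Legendrian dimension, where isotopies are rigid. In \S\ref{s:clasper} we use leaves of dimensions 1 and $d-2$ instead, as Watanabe \cite{W21} did for even $d$, and we arrange that only circles move. Families of circles in dimension at least 5 obey Gromov's $h$-principle for subcritical isotropic embeddings, so the surgeries can be made contact. The description of clasper-bundles by handles of low index is due to Botvinnik and Watanabe \cite{BW1}, who used it to produce metrics of positive scalar curvature; see also Gay \cite{Gay} for dimension 4. In \S\ref{s:duality} we compute the Kontsevich classes of our bundles by the localization method of Kuperberg--Thurston \cite{KT} and Lescop \cite{Les}, which \cite{W06,W21} adapted to families. We give this computation in full, with the normalization of forms in Appendix~\ref{s:normal}.

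We do not determine the homotopy type of $\Cont(S^d,\xi_\st)$, and we do not decide whether the compactly supported symplectomorphism group of $\R^{2n}$ is contractible. These questions are discussed in \S\ref{s:directions}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kontsevich's characteristic classes}\label{s:kon}

Throughout, $d=2n-1\geq5$ and $S^d=\R^d\cup\{\infty\}$.

\subsection{Trivalent graphs}
Let $\calA_{2k}$ be the real vector space spanned by the connected vertex-oriented trivalent graphs with $2k$ vertices, modulo the AS and IHX relations. A graph with a self-loop is zero in $\calA_{2k}$, and we exclude such graphs from now on. The $\mathfrak{sl}_2$ weight system does not vanish on the necklace of $k$ double edges, so $\calA_{2k}\neq0$ for all $k\geq1$. For $k=1,\dots,11$ the dimensions are $1,1,1,2,2,3,4,5,6,8,9$ (see the table in \cite{W06}).

\subsection{Framed bundles}
Unless stated otherwise, a \emph{bundle} is a smooth $S^d$-bundle that is trivialized near a section $\infty$. Bundles are classified by
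\[ \calM=B\Diff_c(\R^d)\simeq B\Diff(D^d\mbox{ rel }\partial). \]
A \emph{framing} is a trivialization of the vertical tangent bundle away from $\infty$ that agrees near $\infty$ with the Euclidean framing $\tau_0$. Framed bundles are classified by a space $\Mfr$, and there is a fibration
\begin{equation}\label{eq:fib}
\Omega^dSO(d)\to\Mfr\to\calM.
\end{equation}
We write $\Mfr_0$ for the component of $(S^d,\tau_0)$.

\subsection{The classes}
For a bundle $E\to B$, let $C_j(E)$ be the fiberwise Fulton--MacPherson compactification of the space of $j$ distinct points other than $\infty$. A framing determines a Gauss map $p:\partial C_2(E)\to S^{d-1}$ on the fiberwise boundary. A \emph{propagator} is a closed $(d-1)$-form $\omega$ on $C_2(E)$ that changes sign when the two points are exchanged and whose boundary value is the pullback by $p$ of the invariant unit volume form. The cohomology of a fiber of $(C_2(E),\partial C_2(E))$ vanishes in degrees at most $d$. Hence propagators exist, and a propagator given over a submanifold of $B$ extends over $B$ \cite[Appendix A]{W06}.

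\begin{Thm}[Kontsevich \cite{Kon}; see \cite{W06,W09}]\label{thm:kon}
Let $E\to B$ be a framed bundle over a closed oriented manifold of dimension $k(d-3)$, with a propagator $\omega$. Then
\begin{equation}\label{eq:zeta}
\zeta_{2k}(E)=\sum_{\Gamma}\frac{[\Gamma]}{|\Aut\Gamma|}\int_{C_{2k}(E)}\ \bigwedge_{e}\phi_e^*\omega\ \in\calA_{2k}
\end{equation}
depends only on the class of $E$ in $H_{k(d-3)}(\Mfr;\Q)$ and defines a linear map on that group.
\end{Thm}

Here $\Gamma$ runs over the connected trivalent graphs with $2k$ vertices, $e$ runs over the edges of $\Gamma$, and $\phi_e$ picks out the two ends of $e$. To write a summand one numbers the vertices and directs the edges. These choices determine the vertex orientation, in such a way that the summand does not depend on them.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Contact clasper-bundles}\label{s:clasper}

Let $G$ be the group of contactomorphisms of $(S^d,\xi_\st)$ that are the identity near $\infty$. The complement of $\infty$ is contactomorphic to $\R^d$ with the structure $\ker(dz-\sum y_i\,dx_i)$ \cite[\S2.1]{Ge}, so $G$ is also the group of compactly supported contactomorphisms of the latter. Forgetting the contact structure gives a map $BG\to\calM$.

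\begin{Thm}\label{thm:main}
Let $d\geq5$ be odd and let $k\geq1$. To each connected trivalent graph $\Gamma$ with $2k$ vertices one can assign a class
\[ y_\Gamma\in\pi_{k(d-3)}BG\otimes\Q \]
with the following property. If $[\Gamma_1],\dots,[\Gamma_s]$ are linearly independent in $\calA_{2k}$, then the images of $y_{\Gamma_1},\dots,y_{\Gamma_s}$ in $\pi_{k(d-3)}\calM\otimes\Q$ are linearly independent.
\end{Thm}

\begin{Cor}\label{cor:sphere}
Let $\xi$ be any cooriented contact structure on $S^d$, where $d=2n-1\geq5$. For all $k\geq1$,
\[ \dim\pi_{k(d-3)-1}\Cont(S^d,\xi)\otimes\Q\geq\dim\calA_{2k}. \]
In particular the identity component of $\Cont(S^d,\xi)$ is not weakly equivalent to a finite dimensional complex. For $\xi=\xi_\st$ the inequality also holds for the quotient by $\pi_{k(d-3)-1}U(n)\otimes\Q$.
\end{Cor}
\begin{proof}
The contact dilations $(x,y,z)\mapsto(tx,ty,t^2z)$ conjugate any compact family in $G$ into a Darboux ball of $\xi$. The map $SO(d+1)\times\Diff_c(\R^d)\to\Diff^+(S^d)$ is a weak equivalence, so the classes of Theorem~\ref{thm:main} remain independent in $\pi_*\Diff^+(S^d)\otimes\Q$, even modulo $SO(d+1)$. This gives both inequalities. The rational homotopy of a connected topological group injects into its rational homology, which gives the remaining claim.
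\end{proof}

Let $\calL_n$ be the group of \emph{Liouville automorphisms} of $\R^{2n}$, that is, of symplectomorphisms that preserve the radial Liouville form outside a compact set. By the theorems of Gromov \cite{Gr} and Eliashberg \cite{El,EM2}, $\calL_2\simeq U(2)$.

\begin{Cor}\label{cor:liouville}
For $n\geq3$ the inclusion $U(n)\to\calL_n$ is not a weak homotopy equivalence.
\end{Cor}

In this section we construct the contact bundles. Theorem~\ref{thm:main} and Corollary~\ref{cor:liouville} are proved in \S\ref{ss:proof}.

\subsection{$Y$-surgery by moving an arc}\label{ss:Y}
Let $q=1$ or $q=d-2$. Take three unknotted spheres in $\R^d$, of dimensions $d-2$, $1$ and $q$, with disjoint standard spanning disks. Join the spheres by a tree that misses the interiors of the disks, and let $V$ be a regular neighborhood of the union of the spheres and the tree. We call $V$ a \emph{handlebody of type} I if $q=1$ and \emph{of type} II if $q=d-2$. The three spheres are its \emph{leaves}, numbered $0,1,2$, and leaf $0$ is its \emph{root}.

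A thickening of the disk spanning the root is a handle $A=D^1\times D^{d-1}$ attached to $V$ along $D^1\times S^{d-2}$. We call $\partial D^1\times D^{d-1}$ the \emph{ends} of $A$ and $D^1\times\{0\}$ its \emph{arc}. Put
\[ U=V\cup A\simeq S^1\vee S^q. \]
Adding thickenings of the other two disks to $U$ gives a ball $\bar U$, in which the arc is unknotted and has its end points on the boundary. Let $B=S^{q-1}$. When $q=1$ we orient $B=S^0$ so that the base point counts negatively.

\begin{Lem}\label{lem:arcs}
There is a family of embeddings $a_b:A\to U$, $b\in B$, equal to the inclusion near the ends and for the base point $b$, such that:
\begin{enumerate}
\item[(Y1)] the family of arcs represents the Whitehead product of the two spheres of $U\simeq S^1\vee S^q$ in $\pi_{q-1}(\Omega U)=\pi_q(U)$;
\item[(Y2)] as a family of embeddings $A\to\bar U$ it is isotopic to the constant family, relative to the ends and to the base point.
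\end{enumerate}
\end{Lem}
\begin{proof}
Since $q-1\leq d-3$, general position gives a family of embedded arcs satisfying (Y1). The space of long arcs in $D^d$ is $(2d-7)$-connected \cite{Bu}, so this family can be contracted in $\bar U$. Carry the normal framing of the original arc backwards along the contraction, and thicken.
\end{proof}

We fix such a family and an isotopy as in (Y2). Let $V_b$ be the closure of $U\setminus a_b(A)$. The embedding $a_b$ identifies $\partial V$ with $\partial V_b$, and we extend this identification to a collar. The $V_b$ form a bundle $\tV\to B$ with trivialized boundary. The operation of replacing $V$ by $V_b$ is called \emph{$Y$-surgery}. A single $Y$-surgery gives a trivial bundle, through the diffeomorphism
\[ g_b:(S^d\setminus V)\cup V_b\to S^d \]
that is $a_b$ on $A$, the inclusion on $V_b$, and the identity outside $U$.

Pulling back $\tau_0$ by the isotopy (Y2) gives a homotopy from $g^*\tau_0$ to $\tau_0$ on $A$. Extend it to a homotopy $\tau_t$ of framings that starts at $g^*\tau_0$ and is constant outside $U$ and over the base point. Then $\tau_1$ equals $\tau_0$ outside $V$, and we may assume that it does so near $\partial V$ as well. We give $\tV$ the framing $\tau_1$.

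There is a second description of $Y$-surgery. Let $\widehat V$ be the union of $U$ and a second copy $A'$ of $A$, glued along the ends. Then $\partial\widehat V=\partial V$. The arcs of $a_b(A)$ and of $A'$ form a framed circle $c_b\subset\widehat V$.

\begin{Lem}\label{lem:circle}
The manifold $\widehat V$ is obtained from $V$ by surgery on the root. Surgery on the circles $c_b$ turns $\widehat V\times B$ into $\tV$, relative to the boundary.
\end{Lem}
\begin{proof}
Surgery on $c_b$ replaces $a_b(A)\cup A'=S^1\times D^{d-1}$ by $D^2\times S^{d-2}$. The latter meets $V_b$ in the product of half of $\partial D^2$ with $S^{d-2}$, so it only adds a collar to $V_b$. For the base point $b$ the result is $V$, and the belt sphere of the surgery is parallel to the root.
\end{proof}

\subsection{Graph clasper-bundles}\label{ss:graph}
A \emph{system} is a finite collection of disjoint handlebodies $V_j\subset\R^d$, each with a $Y$-surgery $\tV_j\to B_j$ as above. The sets $U_j$ and $\bar U_j$ may meet the other handlebodies. Performing all the $Y$-surgeries gives a framed family of manifolds over $\prod_jB_j$.

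Let $\Gamma$ be a connected trivalent graph with $2k$ vertices. Direct its edges so that each vertex has one or two incoming edges. This is possible: join a new vertex to all the vertices of $\Gamma$ and follow an Euler tour. Let $\VI$ and $\VII$ be the sets of vertices with one and with two incoming edges. Each has $k$ elements. At every vertex choose an incoming edge and call it the \emph{root edge}.

For each edge take a standard Hopf link $S^1\sqcup S^{d-2}$, each link in its own small ball. Assign the circle to the tail of the edge and the $(d-2)$-sphere to its head. For each vertex $v$, join its three spheres by a tree that misses the interiors of all the spanning disks, and thicken. We obtain disjoint handlebodies $V_v$, of type I for $v\in\VI$ and of type II for $v\in\VII$. The root of $V_v$ is the sphere of the root edge.

\begin{Def}
The \emph{graph clasper-bundle} of $\Gamma$ is the framed family over $\prod_vB_v$ given by the system $\{V_v\}$. Its base is a disjoint union of copies of
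\[ \BII=\prod_{v\in\VII}S^{d-3}, \]
one for each subset $T\subset\VI$, where $T$ is the set of vertices $v\in\VI$ whose parameter is not the base point of $S^0$. We write $E^T\to\BII$ for the part over the copy $T$.
\end{Def}

\subsection{Contact structures}
We use the following results. A \emph{formal isotropic embedding} into a contact manifold is an embedding together with a homotopy, through monomorphisms covering it, from its differential to an isotropic monomorphism.

\begin{Thm}[Gromov; {\cite[\S12.4]{EM1}, \cite[Theorem 7.11]{CE}}]\label{thm:gromov}
Let $\Lambda$ be a closed manifold of dimension less than $n-1$. For any contact manifold of dimension $2n-1$, the space of isotropic embeddings of $\Lambda$ is weakly equivalent, by inclusion, to the space of formal isotropic embeddings.
\end{Thm}

\begin{Thm}[Cieliebak--Eliashberg {\cite[Corollary 14.2]{CE}}]\label{thm:CE}
A flexible, for example subcritical, Weinstein structure on a product cobordism of dimension $2n>4$ is homotopic to a Weinstein structure without critical points.
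\end{Thm}

\begin{Prop}\label{prop:contact}
For every $T\subset\VI$, the family $E^T$ is the fiberwise boundary of a bundle of Weinstein domains, each homotopic to the standard ball $D^{2n}$. The contact structure on the boundary is standard near $\infty$. Thus $E^T$ is an $S^d$-bundle, and its classifying map lifts to a map $f^T:\BII\to BG$.
\end{Prop}
\begin{proof}
Let $N$ be obtained from $S^d$ by replacing every $V_v$ with $\widehat V_v$. The roots bound disjoint disks, so $N\cong\#^{2k}(S^1\times S^{d-1})$ by Lemma~\ref{lem:circle}. By the same lemma, $E^T$ is obtained from $N\times\BII$ by fiberwise surgery on the family of framed links $\bigcup_vc_{v,b_v}$. Identify $N$ with the boundary of the Weinstein domain $W_1$ obtained from $D^{2n}$ by attaching $2k$ handles of index 1. We can do this so that the contact structure $\xi$ of $N$ is standard near $\infty$. Choose a contact form and a compatible complex structure on $\xi$. They reduce the structure group of $TN$ to $U(n-1)$.

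\emph{Step 1: the framings of the circles can be made unitary.}
Fix $v$ and drop it from the notation. Expressing the $U(n-1)$-structure in the framing of $c_b$ gives a map
\[ S^1\times B\to Z=SO(d)/U(n-1), \]
and we claim that this map is null-homotopic. On $A'$ it does not depend on $b$. By (Y2), the framing along the arc of $a_b(A)$ is homotopic to $\tau_0$ relative to the ends. So on this arc our map is homotopic to $J\circ a_b$, where $J:U\to Z$ expresses the $U(n-1)$-structure in the framing $\tau_0$ of $U$. The space $Z$ is simply connected, so $J$ kills any Whitehead product with an element of $\pi_1(U)$. By (Y1) our map is therefore homotopic to a map independent of $b$. That map is a loop in $Z$, which proves the claim.

A null-homotopy gives a homotopy of frames along $c_b$ from the given framing to a unitary frame whose first vector lies in $\xi$. The first vectors make the family of links into a family of formal isotropic embeddings.

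\emph{Step 2: contact surgery.}
Since $1<n-1$, Theorem~\ref{thm:gromov} applies in $N\setminus\{\infty\}$ and deforms the family to a family of isotropic links. The homotopies of frames can be carried along this deformation by the homotopy lifting property. At the end the unitary frames trivialize the symplectic normal bundles of the links, and the resulting normal framings are homotopic to those carried along by the isotopy of links. Attach Weinstein 2-handles \cite{Wei} along these framed isotropic links. The attaching construction can be performed over a compact parameter space. It gives a bundle of subcritical Weinstein domains $W_b$, $b\in\BII$, whose fiberwise boundary is isomorphic to $E^T$ relative to a neighborhood of $\infty$.

\emph{Step 3: the fibers are standard.}
It suffices to consider the base point $b\in\BII$. We first show that $\pi_1(W_b)=1$. Let $t_v\in\pi_1(N)=\pi_1(W_1)$ be the class of the circle $c_v$ for the base point of $B_v$. These elements generate $\pi_1(N)$ normally, because surgery on all of these circles gives $S^d$.

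In $\pi_1(W_b)$ we have $t_v=1$ for $v\notin T$. For $v\in T$, condition (Y1) shows that $t_v^{\pm1}$ becomes conjugate to a commutator of the two circle leaves of $V_v$, suitably based. Such a leaf belongs to an edge from $v$ to some vertex $w$. It is null-homotopic in $N$ unless this edge is the root edge of $w$, in which case it is conjugate to $t_w^{\pm1}$. Let $T'$ be the set of $v$ with $t_v\neq1$ in $\pi_1(W_b)$. Then both edges leaving a vertex of $T'$ are root edges of vertices of $T'$. There are only $|T'|$ such root edges, so $2|T'|\leq|T'|$ and $T'$ is empty.

Thus $W_b$ is a simply connected 2-handlebody of Euler characteristic 1, and so it is contractible. Its boundary is simply connected because $2n\geq6$. By the $h$-cobordism theorem, the complement of the 0-handle is a product cobordism. Theorem~\ref{thm:CE} now shows that $W_b$ is Weinstein homotopic to the standard ball. In particular $\partial W_b$ is contactomorphic to $(S^d,\xi_\st)$, and by the contact disk theorem \cite[\S2.6]{Ge} the contactomorphism can be chosen to be the identity near $\infty$. By Gray stability the boundary bundle has structure group $G$.
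\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Duality between contact clasper-bundles and characteristic classes}\label{s:duality}

\subsection{A choice of the propagator}
Let $V$ be a handlebody as in \S\ref{ss:Y}. We choose closed forms $\eta_0,\eta_1,\eta_2$ on $V$, dual to its leaves, and closed forms $\teta_0,\teta_1,\teta_2$ on $\tV$ that agree with them near the boundary. All these forms have odd degree.

Take any $\eta_0$ dual to the root. An extension $\teta_0$ exists by Lemma~\ref{lem:extend} in the appendix. For the other two leaves, choose volume forms of total mass 1 on $S^1$ and $S^q$ that vanish near the base points. Their product $\mu$ vanishes on a small neighborhood $O$ of $S^1\vee S^q$ in $S^1\times S^q$. Let $\alpha:U\to O$ be a smooth map inducing the given equivalence $U\simeq S^1\vee S^q$, and let $\eta_1,\eta_2$ be the pullbacks of the two volume forms by $\alpha$.

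By (Y1), the characteristic map of the top cell of $S^1\times S^q$ gives a homotopy from the family $\alpha\circ a_b$ to the constant family $\alpha|_A$, relative to the ends. On each arc parallel to the arc of $A$, it is a map $I\times D^1\times B\to S^1\times S^q$ over which $\mu$ has integral $\pm1$. Define $\tilde\alpha:\tV\to S^1\times S^q$ to be this homotopy on a collar $I\times D^1\times S^{d-2}\times B$ of the lateral boundary of $a_b(A)$, and to be $\alpha$ on the rest of $V_b\subset U$, reparametrized in the collar direction. Then $\tilde\alpha=\alpha$ near $\partial V$. Let $\teta_1,\teta_2$ be the pullbacks of the volume forms by $\tilde\alpha$.

\begin{Lem}\label{lem:triple}
$\int_{\tV}\teta_0\wedge\teta_1\wedge\teta_2=\pm1$.
\end{Lem}
\begin{proof}
The form $\teta_1\wedge\teta_2=\tilde\alpha^*\mu$ is supported in the interior of the collar, and has integral $\pm1$ over each slice $I\times D^1\times\{\mathrm{pt}\}\times B$. The form $\teta_0$ has integral $\pm1$ over $S^{d-2}$. Now apply the K\"unneth formula.
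\end{proof}

\begin{Prop}\label{prop:normal}
The framed family of any system $\{V_j\}$ has a propagator $\omega$ with the following properties.
\begin{enumerate}
\item[(N1)] On the set of pairs with no point in $\tV_j$, the form $\omega$ is pulled back by the projection that forgets the parameter in $B_j$.
\item[(N2)] On $\tV_i\times\tV_j$, where $i\neq j$,
\[ \omega=\sum_{h,h'}\Lk(h,h')\,\teta_h\wedge\teta_{h'}, \]
where $h$ and $h'$ run over the leaves of $V_i$ and $V_j$ whose dimensions add up to $d-1$.
\end{enumerate}
\end{Prop}

The proof is given in Appendix~\ref{s:normal}.

\subsection{Evaluation}
To pass from homology to homotopy we shall need products of clasper-bundles, so we treat a slightly more general situation. Place several copies of the system of $\Gamma$ in disjoint balls, allowing mirror images. Delete handlebodies of type II so that each $v\in\VII$ survives in exactly one copy. Give all copies of a vertex $v\in\VI$ the same parameter in $B_v=S^0$. The result is a framed bundle $E$ over $\prod_vB_v$.

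\begin{Prop}\label{prop:eval}
If all the surviving handlebodies of type {\rm II} lie in one copy, then $\zeta_{2k}(E)=\pm[\Gamma]$. Otherwise $\zeta_{2k}(E)=0$.
\end{Prop}
\begin{proof}
Apply Proposition~\ref{prop:normal} with independent parameters for all the handlebodies, and restrict the propagator to $\prod_vB_v$. Say that a configuration \emph{occupies} the vertex $v$ if one of its points lies in a copy of $\tV_v$. Cut $C_{2k}(E)$ into pieces according to the set of occupied vertices.

Suppose that $v$ is not occupied on some piece. Then the piece is a product with $B_v$, and by (N1) the integrand is pulled back from the other factor. The integral is zero, for degree reasons if $v\in\VII$ and by cancellation if $v\in\VI$. So all $2k$ vertices must be occupied, each by exactly one point.

By (N2), $\omega$ vanishes on pairs of points that lie in handlebodies of different copies. The graphs in (\ref{eq:zeta}) are connected, so all the points must lie in a single copy. This is possible only when that copy contains all the handlebodies of type II.

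In that case, for a graph $\Gamma'$ in (\ref{eq:zeta}), we integrate over one copy of $\prod_v\tV_v$ for each bijection from the vertices of $\Gamma'$ to those of $\Gamma$. By (N2), each factor $\phi_e^*\omega$ is a sum of terms $\pm\teta_h\wedge\teta_{h'}$, one for each edge of $\Gamma$ joining the two vertices in question. Since $\teta_h\wedge\teta_h=0$, a non-zero term in the product uses every edge of $\Gamma$ exactly once. Hence the non-zero terms correspond to the isomorphisms $\Gamma'\to\Gamma$. By Lemma~\ref{lem:triple} each of them contributes $\pm[\Gamma]/|\Aut\Gamma|$. The signs agree, because the summands of (\ref{eq:zeta}) do not depend on the labeling.
\end{proof}

\subsection{Spherical classes}\label{ss:spherical}
Each of $BG$, $\calM$ and $\Mfr$ is a homotopy associative $H$-space. The product shrinks two bundles into disjoint balls and places them side by side. For $BG$ one uses the contact maps $(x,y,z)\mapsto(tx,ty,t^2z+c)$. The maps $BG\to\calM$ and $\Mfr\to\calM$ are $H$-maps.

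The rational homology of a connected homotopy associative $H$-space is a cocommutative Hopf algebra, and the Hurewicz map identifies the rational homotopy with the space of primitives \cite[Appendix]{MM}. The first Eulerian idempotent
\[ \mathsf{e}=\sum_{r\geq1}\frac{(-1)^{r-1}}{r}\,m^{(r)}\circ\bar\Delta^{(r)} \]
takes values in the primitives \cite{Pa}. Here $m^{(r)}$ is the $r$-fold product and $\bar\Delta^{(r)}$ is the $r$-fold reduced coproduct. It is natural for $H$-maps. We define
\[ y_\Gamma=\sum_{T\subset\VI}(-1)^{k-|T|}\,\mathsf{e}\bigl(f^T_*[\BII]\bigr)\ \in\ \pi_{k(d-3)}BG\otimes\Q. \]

To detect $y_\Gamma$ we lift its image in $\calM$ to $\Mfr_0$. Let $F^T$ be the framed fiber of $E^T$ over the base point, and let $\check F^T$ be its mirror image under $x\mapsto-x$. The map $-1$ is central in $GL_d(\R)$ and, as $d$ is odd, it has degree $-1$ on $S^d$. So $\check F^T$ is inverse to $F^T$ in $\pi_0\Mfr$, which is a quotient of $\pi_dSO(d)$. The product of $E^T$ with $\check F^T$ is therefore classified by a map $\bar f^T:\BII\to\Mfr_0$. Since $\calM$ is connected, $\bar f^T$ and $f^T$ become homotopic as maps to $\calM$. Hence
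\[ \bar y_\Gamma=\sum_{T\subset\VI}(-1)^{k-|T|}\,\mathsf{e}\bigl(\bar f^T_*[\BII]\bigr)\ \in\ \pi_{k(d-3)}\Mfr_0\otimes\Q \]
has the same image in $\pi_{k(d-3)}\calM\otimes\Q$ as $y_\Gamma$.

\begin{Lem}\label{lem:zetay}
$\zeta_{2k}(\bar y_\Gamma)=\pm[\Gamma]$.
\end{Lem}
\begin{proof}
For $S\subset\VII$, let $x^T_S$ be the image under $\bar f^T$ of the fundamental class of $\prod_{v\in S}B_v$. These classes have even degree, so
\[ \bar y_\Gamma=\sum_{r\geq1}\frac{(-1)^{r-1}}{r}\sum_{(S_1,\dots,S_r)}\ \sum_{T}(-1)^{k-|T|}\,x^T_{S_1}\cdots x^T_{S_r}, \]
where $(S_1,\dots,S_r)$ runs over the ordered partitions of $\VII$ into non-empty subsets. The innermost sum is the class of a bundle as in Proposition~\ref{prop:eval} with $2r$ copies. The handlebodies of type II that survive in $r$ of the copies are those of $S_1,\dots,S_r$, and the other $r$ copies are mirror images with none. So only the term $r=1$ contributes, and it gives $\pm[\Gamma]$.
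\end{proof}

\subsection{The framing correction}
By (\ref{eq:fib}), the kernel of
\begin{equation}\label{eq:forget}
\pi_{k(d-3)}\Mfr_0\otimes\Q\to\pi_{k(d-3)}\calM\otimes\Q
\end{equation}
is the image of $\pi_{k(d-3)+d}SO(d)\otimes\Q$. The top rational homotopy group of $SO(d)$ is $\pi_{2d-3}SO(d)\otimes\Q\cong\Q$. So (\ref{eq:forget}) is injective for $k\geq2$. For $k=1$ we use the signature defect, as in \cite[\S3]{W06}.

The total space of a framed bundle $E\to S^{d-3}$ is a closed stably framed manifold of dimension $4n-5$. If a disjoint union of $m$ copies of it bounds a compact oriented manifold $W$, put
\[ \sigma(E)=\frac1m\Bigl(\langle L_{n-1}(W,\partial W),[W]\rangle-\mathrm{sign}\,W\Bigr), \]
where the $L$-class is taken relative to the framing. By the signature theorem this does not depend on $W$ or $m$. It is additive on $\pi_{d-3}\Mfr_0$. Indeed, two bundles and their sum bound a framed bundle over a thrice punctured $S^{d-2}$, whose total space has no middle dimensional homology. The Pontryagin class $p_{n-1}$ detects $\pi_{2d-3}SO(d)\otimes\Q$, and it has a non-zero coefficient in $L_{n-1}$. So $\sigma$ is injective on the kernel of (\ref{eq:forget}) when $k=1$.

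\begin{Lem}\label{lem:defect}
If $k=1$, then $\sigma(\bar y_\Gamma)=0$.
\end{Lem}
\begin{proof}
Here $\VI=\{w\}$ and $\BII=S^{d-3}$, and $\bar y_\Gamma$ is the difference of the classes of $\bar f^{\{w\}}$ and $\bar f^{\emptyset}$. Each of these two bundles is obtained from $S^d\times S^{d-3}$ by $Y$-surgeries in disjoint handlebodies. By Lemma~\ref{lem:circle}, each $Y$-surgery is the result of a surgery on the root followed by a surgery on a circle. Attach the fiberwise traces $Q_j$ of these surgeries to $D^{d+1}\times S^{d-3}$, and let $W$ be the resulting manifold.

The stable framing of $\partial W$ extends over the complement of the interiors of the $Q_j$. So the relative $L$-number of $W$ is the sum of those of the $Q_j$. For a handlebody of type I, $Q_j$ and its boundary framing are products with $S^{d-3}$, and the number is zero. The unique handlebody of type II contributes the same number to both bundles.

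It remains to see that $\mathrm{sign}\,W=0$. A fiber of $W$ has some number $l$ of handles of index 2 and the same number of index $d-1$. So $H_{d-1}(W;\Q)$ has dimension $2l$, and the classes carried by a fiber span an isotropic subspace of dimension $l$. The intersection form is non-degenerate, since $\partial W$ has no homology in degrees $d-2$ and $d-1$. Hence the signature is zero.
\end{proof}

\subsection{Proofs of the main results}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\sum_i\lambda_iy_{\Gamma_i}$ has zero image in $\pi_{k(d-3)}\calM\otimes\Q$. Then $\bar y=\sum_i\lambda_i\bar y_{\Gamma_i}$ lies in the kernel of (\ref{eq:forget}). If $k\geq2$ this kernel is zero. If $k=1$, then $\sigma$ is injective on it and $\sigma(\bar y)=0$ by Lemma~\ref{lem:defect}. In both cases $\bar y=0$. Lemma~\ref{lem:zetay} gives $\sum_i\pm\lambda_i[\Gamma_i]=0$, so all the $\lambda_i$ vanish.
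\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
By Moser's argument, the completions of the Weinstein domains in Proposition~\ref{prop:contact} form a bundle with structure group $\calL_n$ (see \cite[Chapter 11]{CE}). Suppose that $U(n)\to\calL_n$ is a weak equivalence. Then, as a smooth sphere bundle, each $E^T$ is the sphere bundle of a vector bundle. So its classifying map $\BII\to\calM$ factors through the homotopy pullback of
\[ \calM\to B\Diff^+(S^d)\leftarrow BSO(d+1). \]
This pullback is weakly contractible, because $SO(d+1)\times\Diff_c(\R^d)\to\Diff^+(S^d)$ is a weak equivalence. Then every $y_\Gamma$ has zero image in $\pi_*\calM\otimes\Q$, which contradicts Theorem~\ref{thm:main}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further directions}\label{s:directions}

Our construction breaks down for $d=3$, as it must. There the circles are Legendrian, so Theorem~\ref{thm:gromov} does not apply, and clasper surgery changes the fundamental group.

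The kernel of $\calL_n\to\Cont(S^{2n-1},\xi_\st)$ is the group $\Symp_c(\R^{2n})$ of compactly supported symplectomorphisms. It is contractible for $n=2$ \cite{Gr}. Our contact bundles are filled by Weinstein balls, so they give no element of it. For a non-standard symplectic disk, see \cite{CKS}.

\begin{Prob}
Do the even dimensional Kontsevich classes vanish on bundles with structure group $\Symp_c(\R^{2n})$?
\end{Prob}

The proof of Proposition~\ref{prop:contact} uses little about the family of circles. It may therefore apply to surgeries at vertices of higher valence, such as those of \cite{BW2}, if these can be described by subcritical handles.

\begin{Prob}
Determine the image and the kernel of $\pi_*BG\otimes\Q\to\pi_*\calM\otimes\Q$. In particular, does $y_\Gamma$ depend, up to sign, only on $[\Gamma]$, and not on the directions of the edges and the choice of roots?
\end{Prob}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
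\appendix
\section{Simultaneous normalization of the propagator}\label{s:normal}

We prove Proposition~\ref{prop:normal}. Cohomology is taken with real coefficients. First consider a single handlebody $V$, and let $E\to B$ be the framed bundle given by its $Y$-surgery alone. Let $\omega_0$ be any propagator of $(S^d,\tau_0)$.

\begin{Lem}\label{lem:single}
The bundle $E$ has a propagator $\omega_V$ that equals $\omega_0$ on a neighborhood of the set of pairs with no point in the interior of $\tV$.
\end{Lem}
\begin{proof}
Let $X\subset S^d$ be the exterior of a slightly smaller copy of $V$, so that the bundle and its framing are standard on $X$. Recall from \S\ref{ss:Y} the trivialization $g$ and the homotopy of framings $\tau_t$. Choose a propagator $\Omega$ for the framing $\tau_t$ over $B\times I$ that starts at $g^*\omega_0$, and let $\omega'$ be its final value. On $C_2(X)\times B$, the form $\omega'-\omega_0$ vanishes along the faces where the two points collide or where one of them is at infinity. So it defines a class
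\[ \delta\in H^{d-1}\bigl(((X\wedge X)/\Delta)\wedge B_+\bigr), \]
where $X$ is based at $\infty$ and $\Delta$ is the diagonal. We claim that $\delta=0$.

By Alexander duality, $X$ has the homology of a subspace $L_0\vee L_1\vee L_2$, with wedge point $\infty$, in which $L_i$ is a sphere linking the $i$-th leaf. We take for $L_0$ a circle through $\infty$ that meets $\bar U$ exactly in the arc of $A$. We take $L_1$ and $L_2$ disjoint from $U$, each joined to $\infty$ by an arc. Then $(X\wedge X)/\Delta$ has the homology of the wedge of the spaces $L_i\wedge L_j$ for $i\neq j$ and $(L_i\wedge L_i)/\Delta$. We check the summands in turn, using thin neighborhoods of the $L_i$ to work with forms.

Suppose that $i,j\neq0$. Then $g$ is the identity and $\tau_t$ is constant near $L_i\cup L_j$. On pairs in this set, $\Omega-\omega_0$ vanishes for $t=0$ and along the faces above. So $\delta$ vanishes on the summand by homotopy invariance.

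Suppose that $i=j=0$. The isotopy (Y2), extended by the identity, deforms $g$ to the inclusion through embeddings of a neighborhood of $L_0$, and $\tau_t$ is the pullback of $\tau_0$ by these embeddings. Let $\Omega'$ be the pullback of $\omega_0$ by the same embeddings. Then $\Omega-\Omega'$ vanishes for $t=0$ and along the faces, and it equals $\omega'-\omega_0$ for $t=1$. Again $\delta$ vanishes on the summand.

Suppose that exactly one of the indices is $0$, say $i=0$. The diagonal plays no role here, so $\delta$ is represented by $g^*\omega_0-\omega_0$. Its periods are linking numbers of $L_j$ with cycles in $U$ swept out by the arcs of $a_b(A)$, relative to the constant family. By (Y1) these cycles are null-homologous in $U$, since a Whitehead product has zero Hurewicz image. This proves the claim.

So $\omega'-\omega_0=d\gamma$ on $C_2(X)\times B$, where $\gamma$ vanishes along the faces. After shrinking $X$ slightly, extend $\gamma$ to a form on $C_2(E)$ that vanishes on the fiberwise boundary. The antisymmetric part of $\omega'-d\gamma$ is the required propagator.
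\end{proof}

\begin{Lem}\label{lem:extend}
Every closed form of positive degree on $V$ agrees near $\partial V$ with a closed form on $\tV$.
\end{Lem}
\begin{proof}
This is clear for exact forms. For a sphere $L\subset\R^d\setminus V$, integrating $\omega_V$ over $L$ in the second variable gives a closed form on $\tV$. Near $\partial V$ it agrees with the closed form on $V$ obtained in the same way from $\omega_0$. As $L$ runs over spheres linking the three leaves, the latter forms represent a basis of the reduced cohomology of $V$.
\end{proof}

\begin{Lem}\label{lem:vanish}
$H^1(\tV,\partial\tV)=H^{d-2}(\tV,\partial\tV)=0$.
\end{Lem}
\begin{proof}
A fiber $V_b$ is the exterior of an arc in $U$, so it has homology only in degrees $0$, $1$ and $d-2$. By duality, $H^*(V_b,\partial V_b)$ is concentrated in degrees $2$, $d-1$ and $d$. The base is $S^0$ or $S^{d-3}$, and $d\geq5$, so the total degrees $1$ and $d-2$ do not occur.
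\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Choose disjoint regular neighborhoods $V_j^+$ of the handlebodies, and extend the forms $\eta_h$ to them. For $i\neq j$, the class of a propagator of $S^d$ in $H^{d-1}(V_i^+\times V_j^+)$ is given by the linking numbers of the leaves. So by adding an exact antisymmetric form we obtain a propagator $\omega_0$ of $S^d$ with
\[ \omega_0=\sum_{h,h'}\Lk(h,h')\,\eta_h\wedge\eta_{h'}\qquad\mbox{on }V_i^+\times V_j^+ \]
for all $i\neq j$. Let $\omega_i$ be the propagator given by Lemma~\ref{lem:single} for $V_i$ and this $\omega_0$.

For $j\neq i$, consider on $\tV_i\times V_j^+$ the closed form
\[ \theta=\omega_i-\sum_{h,h'}\Lk(h,h')\,\teta_h\wedge\eta_{h'}. \]
It vanishes near $\partial\tV_i\times V_j^+$. The cohomology of $V_j^+$ lies in degrees $0$, $1$ and $d-2$. So by Lemma~\ref{lem:vanish}, the relative class of $\theta$ is determined by its restriction to $\tV_i\times\{y\}$ for a point $y\in V_j^+$. There $\theta$ equals $\omega_i$.

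Choose a path from $y$ to infinity that avoids $V_i$. Let $\lambda$ be the $(d-2)$-form on $\tV_i$ obtained by integrating $\omega_i$ along this path in the second variable. The form $\omega_i$ vanishes when the second point is fixed at infinity, so $d\lambda=\pm\omega_i|_{\tV_i\times\{y\}}$. Near the boundary, $\lambda$ agrees with the form $\lambda_0$ on $V_i$ obtained in the same way from $\omega_0$. The form $\lambda_0$ is closed, because $\omega_0$ vanishes on $V_i\times\{y\}$. Let $\tilde\lambda_0$ be a closed extension of it as in Lemma~\ref{lem:extend}. Then $\pm(\lambda-\tilde\lambda_0)$ is a primitive of $\omega_i|_{\tV_i\times\{y\}}$ that vanishes near the boundary. Hence the relative class of $\theta$ is zero.

So $\theta=d\gamma$, where $\gamma$ vanishes near $\partial\tV_i\times V_j^+$. Let $\chi$ be a function with compact support in the interior of $V_j^+$ that equals 1 near $V_j$. Subtract $d(\chi\gamma)$ from $\omega_i$, and make the corresponding change on $V_j^+\times\tV_i$ to preserve antisymmetry. Do this for all $j\neq i$. Then $\omega_i$ still has the property in Lemma~\ref{lem:single}, and in addition
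\[ \omega_i=\sum_{h,h'}\Lk(h,h')\,\teta_h\wedge\eta_{h'}\qquad\mbox{near }\tV_i\times V_j. \]

Finally, define $\omega$ on the family of the whole system. On pairs that meet no $\tV_j$, put $\omega=\omega_0$. On pairs that meet $\tV_i$ and no other handlebody, put $\omega=\omega_i$. On $\tV_i\times\tV_j$ with $i\neq j$, use the formula in (N2). These definitions agree near the common boundaries, because $\omega_i=\omega_0$ and $\teta_h=\eta_h$ there. They give a propagator that satisfies (N1) and (N2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
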